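\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{CC}
\newcommand{\ed}{\operatorname{ed}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Communicating an Edited File:\\
Almost Optimal Deterministic Document Exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time protocol in which Bob conveys an
arbitrary $n$-bit file to Alice with one message of $O(k\log n\log\log n)$
bits, provided her file is within $k$ insertions and deletions of his.
For $k\le n^{0.99}$ this is optimal up to a factor $O(\log\log n)$.
Previous protocols lose a factor of order $\log n$.
\end{abstract}

\section{Introduction}

Alice holds a string $x$, Bob holds a string $y$, and Alice has to output $y$.
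Buhrman, Klauck, Vereshchagin and Vit\'anyi \cite{BKVV} proposed to measure
the cost of this task, the identity function $I$, on the individual pair
$(x,y)$. Their motivation came from replicated files, which are long, far from
random, and closely related to one another. Using a theorem of Muchnik, they
showed that on every pair some simple partial protocol communicates only
$C(y|x)+O(\log n)$ bits, where $C$ is Kolmogorov complexity. That protocol
obeys no time bound.

The standard way in which two files are related is that one is an edited copy
of the other. Let $\ed(x,y)$ be the least number of insertions and deletions
of single symbols that turn $x$ into $y$. A substitution counts as two edits.
If the strings have length at most $n$ and $\ed(x,y)\le k$, then
$C(y|x)=O(k\log n)$. The \emph{document exchange problem}, which goes back to
Orlitsky \cite{Or93}, asks for an efficient protocol that reaches this bound.
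We want it to be deterministic and to work for every such pair, however
repetitive the files are and wherever the edits fall.

{\bf Results and Related Work:}
The main result is the following.

\begin{theorem}\label{main}
For all $n\ge4$ and $k\ge1$, and every alphabet of size $n^{O(1)}$, there is a
deterministic one-way protocol in which Bob sends
\[
O(k\log n\log\log n)
\]
bits, and Alice outputs $y$ whenever $|x|,|y|\le n$ and $\ed(x,y)\le k$.
Both parties run in time polynomial in $n$, with an exponent that does not
depend on $k$.
\end{theorem}

To our knowledge the best previous bound for deterministic polynomial-time
protocols is $O(k\log^2(n/k))$. It was obtained independently by Cheng, Jin,
Li and Wu \cite{CJLW} and by Haeupler \cite{Ha19}, and improved Belazzougui's
$O(k^2+k\log^2n)$ \cite{Be15}. The lower bound is $\Omega(k\log(n/k))$. For
$k\le n^{1-\gamma}$, with $\gamma>0$ fixed, Theorem~\ref{main} reduces the gap
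from $\log n$ to $\log\log n$. We do not remove this last factor, and for $k$
close to $n$ the earlier bound remains the better one.

The bound $O(k\log n)$ was known when one of the requirements is dropped.
It holds for randomized protocols \cite{Ha19}, for a uniformly random $y$
\cite{CJLW}, and for constant $k$ in time $n^{O(k)}$ \cite{SGB}.
Bauwens and Zimand \cite{BZ} reach $C(y|x)+O(\log^2n)$ on all pairs, given
the target length, with a randomized polynomial-time sender but no time bound
on the receiver.

The protocols of \cite{IMS,CJLW,Ha19} cut $y$ into blocks and halve the blocks
repeatedly. When $k\le n^{1-\gamma}$ there are about $\log n$ halving steps,
and each costs about $k\log n$ bits. We use the same step
(Lemma~\ref{halve}), but only $O(\log\log n)$ times. Certain substrings of $y$,
called windows, are classified as frequent or rare. The frequent ones form a
dictionary, and halving can stop at dictionary words. The minimal rare ones
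serve as landmarks, and halving can start from the pieces between landmarks.
Such a piece is only $O(\log^2n)$ dictionary words long. The key point is
Lemma~\ref{stable}: although an edit meets windows at $\log n$ different
scales, it changes the classification of only $O(1)$ of them.

Several ingredients are borrowed. The windows are a form of locally consistent
parsing \cite{SV,MSU}, based on the coin tossing of Cole and Vishkin \cite{CV}.
Such parsings were applied to document exchange in \cite{CPSV}. A threshold
that grows with the depth in a hierarchy is used to limit sensitivity in the
differentially private algorithm PrivTree \cite{ZXX}. Reassembling a string
from a reconciled collection of its substrings appears in \cite{ACT,CJLW}.

\section{The identity function under edits}

We begin with some standard facts. Logarithms are binary, and we may assume
$k\le n$. All lengths and alphabet sizes below are $n^{O(1)}$, and all
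computations take polynomial time unless stated otherwise. An \emph{interval}
of a string is a set of consecutive positions. It \emph{spells} a substring.

(1) Let $j=\lfloor k/2\rfloor$. Every binary $x$ of length $n$ has at least
$\binom nj$ strings of length $n$ within $k$ edits. Hence one of them has
$C(y|x)\ge\log\binom nj-1$, and $\Omega(k\log(n/k))$ bits must be communicated.\\
Indeed, let $x'$ be $x$ without its last $j$ bits. Given a set $J$ of $j$
positions, write $x'$ on the positions outside $J$. On each position of $J$
write the complement of the next bit of $x'$, or $0$ if there is none.
Embedding $x'$ greedily in the result recovers $J$.

(2) Without a time bound, $O(k\log n)$ bits suffice \cite{Or93}.\\
Indeed, $n^{O(k)}$ colours are enough to give different colours to all strings
within $2k$ edits of each other. Bob sends the colour of $y$.

(3) Let $\ed(x,y)\le k$. Fix a common subsequence that leaves at most $k$
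symbols unmatched in the two strings together. Call an interval of either
string \emph{intact} if its symbols are matched with consecutive symbols of the
other string. Then each string has at most $k$ \emph{damaged} positions such
that every interval avoiding them is intact.\\
Indeed, in $x$ take the unmatched positions. In addition, for each unmatched
position of $y$, take the partner of the last matched position before it, if
there is one. Do the same in $y$.

(4) Suppose Bob has a list of $m=n^{O(1)}$ records of $w$ bits each, and Alice
has a list of the same format that differs from his in at most $t$ records.
Then she can learn his list from $O(t(w+\log n))$ bits.\\
Indeed, regard the records as elements of a field of characteristic two with
more than $m$ elements. Bob sends $2t$ Reed--Solomon syndromes, and Alice
subtracts her own and decodes. If $t=0$, nothing is sent.

(5) Suppose Alice and Bob have sets of $O(\log n)$-bit words whose symmetric
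difference has at most $t$ elements. Then she can learn his set from
$O(t\log n)$ bits.\\
Indeed, apply item (4) to the characteristic vectors.

(6) Given a family of $n^{O(1)}$ strings over an alphabet $\Sigma$, Bob can
find a prime $p$ with $|\Sigma|<p\le n^{O(1)}$ such that
\[
H(u)=(|u|,\ u\bmod p)
\]
is injective on the family. Here $u$ is read as a number in base $|\Sigma|$.\\
Indeed, the nonzero differences of members of the family have only $n^{O(1)}$
prime divisors altogether.

We call $H(u)$ the \emph{name} of $u$. Names have $O(\log n)$ bits, and the
name of a single symbol reveals that symbol. Bob does not know $x$, so the
names of substrings of $x$ may collide with each other and with the names of
substrings of $y$. The proofs below allow for this.

A \emph{cutting rule} is a polynomial-time map, available to both parties, that
cuts every nonempty string into one or two nonempty pieces. The next lemma is
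the halving step of \cite{CJLW,Ha19}, stated for an arbitrary rule.

\begin{lemma}\label{halve}
Let Alice hold $X$ and Bob hold $Y$, with $\ed(X,Y)\le K$. Let $H$ be known to
both and injective on the substrings of $Y$. Suppose that $Y=u_1\cdots u_m$
with all $u_i$ nonempty, and that Alice knows $H(u_1),\dots,H(u_m)$. Then from
$O(K\log n)$ bits she can learn, in order, the names of the pieces into which a
given rule cuts $u_1,\dots,u_m$.
\end{lemma}

\begin{proof}
By dynamic programming, Alice assigns disjoint intervals of $X$, from left to
right, to as many indices $i$ as possible. The interval assigned to $i$ must
spell a string with name $H(u_i)$. At least $m-K$ of the $u_i$ are intact, so
at least $m-K$ indices receive an interval.

At most $K$ of the assigned intervals contain a damaged position. Each of the
others spells a substring of $Y$, and therefore spells exactly its $u_i$.
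So Alice has a correct guess for all but $2K$ of the $u_i$. Let the $i$th
record consist of the names of the pieces of $u_i$. She computes these records
from her guesses and corrects them by item (4).
\end{proof}

\section{Windows}

We construct sets of strings $W_0,W_1,\dots$ that depend only on $n$ and the
alphabet. An interval of a string $z$ is an \emph{$\ell$-window}, or a window
of \emph{level} $\ell$, if it spells a member of $W_\ell$. Thus being a window
depends only on what the interval spells.

No $\ell$-window will contain another. So the $\ell$-windows of $z$ form a
sequence in which both the left ends and the right ends strictly increase.
A \emph{run} is a maximal group of consecutive $\ell$-windows that spell the
same string. Put $L=\lfloor\log n\rfloor+1$.

\begin{lemma}\label{windows}
The sets $W_\ell$ can be chosen so that the windows of every string $z$ of
length at most $n$ are computable in polynomial time, the $0$-windows are the
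single positions, and the following hold.
\begin{enumerate}
\item[(a)] No $\ell$-window contains another. From $w\in W_\ell$ one can compute
a number $\pi(w)$ with $1\le\pi(w)\le|w|$ such that the $\ell$-window following
an occurrence of $w$, if there is one, starts $\pi(w)$ positions later.
\item[(b)] Every $(\ell+1)$-window is the union of at least two consecutive
$\ell$-windows, and these form $O(\log n)$ runs.
\item[(c)] Apart from those in $O(\log n)$ runs, every $\ell$-window is
contained in an $(\ell+1)$-window.
\item[(d)] Every position lies in at most six $\ell$-windows.
\item[(e)] There are no windows of level $L$ or higher.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ be the alphabet, with $\pi=1$. Suppose that $W_\ell$ has been defined
and satisfies (a) and (d). Let $R_1,\dots,R_s$ be the runs of $\ell$-windows of
$z$, and let $v_j$ be the string spelled by the windows of $R_j$. Then
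$v_j\ne v_{j+1}$.

For different binary strings $v,v'$ of equal length, let $\varphi(v,v')$ consist
of the first index at which they differ and the bit of $v$ at that index. If
$v\ne v'$ and $v'\ne v''$, then $\varphi(v,v')\ne\varphi(v',v'')$: when the two
indices agree, the two bits differ.

Encode strings of length at most $n$ injectively by binary strings of a common
length $O(n\log n)$. Put $a_j=\varphi(v_j,v_{j+1})$, written with a fixed number
$O(\log n)$ of bits, and put $b_j=\varphi(a_j,a_{j+1})$. The number $b_j$
depends only on $v_j,v_{j+1},v_{j+2}$. It takes one of $B=O(\log n)$ values, and
$b_j\ne b_{j+1}$.

Call $j\in\{1,\dots,s-4\}$ a \emph{mark} if $b_j>b_{j+1}<b_{j+2}$. This depends
only on $v_j,\dots,v_{j+4}$. Two marks are never adjacent. A stretch of the
sequence $b$ without an interior local minimum first rises and then falls, so
it has fewer than $2B$ terms. Hence consecutive marks are $O(\log n)$ apart, and
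only $O(\log n)$ runs precede the first mark or follow the last. If there is at
most one mark, then $s=O(\log n)$.

For every two consecutive marks $j<j'$, declare the union of the $\ell$-windows
from the last one of $R_j$ to the first one of $R_{j'+4}$ to be an
$(\ell+1)$-window. This union is an interval, because consecutive
$\ell$-windows overlap or abut by (a). It contains no further $\ell$-windows.

We check that this notion depends only on what an interval spells. The
$\ell$-windows inside an interval are consecutive, and they can be read off
from its contents. Suppose that they form $s'$ runs. The interval is an
$(\ell+1)$-window exactly when these windows cover it, the first and last of
their runs have one window each, $s'>5$, and the marks of their run sequence
are precisely $1$ and $s'-4$. So the set $W_{\ell+1}$ is well defined.

Properties (b) and (c) follow from the spacing of the marks. Both ends of the
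new windows strictly increase with $j$. The window after the one given by
$j<j'$ starts at the last $\ell$-window of $R_{j'}$. This is the fifth run from
the end of the current window, so its location can be read off from the
contents. This proves (a).

For (d), the $\ell$-windows containing a position $p$ belong to runs with
indices in some range $[\alpha,\beta]$, where $\beta-\alpha\le5$. If the window
given by $j<j'$ contains $p$, then $j\le\beta$ and $j'\ge\alpha-4$. The range
$[\alpha-4,\beta]$ has at most ten elements and so at most five marks. This
leaves at most five pairs with $j$ in the range, and at most one pair with
$j<\alpha-4\le j'$.

Finally, there are at most half as many $(\ell+1)$-windows as $\ell$-windows,
which gives (e).
\end{proof}

By (b), a window of level higher than $\ell$ contains two $\ell$-windows. By
(a), it therefore cannot lie inside an $\ell$-window. So the sets $W_\ell$ are
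disjoint, and a window properly contained in another has a lower level.

\begin{lemma}\label{chains}
The windows of all levels that contain a given position can be divided into at
most $36$ chains under inclusion.
\end{lemma}

\begin{proof}
Fix the position $p$. Let $r_\ell(i)$ be the $i$th smallest among the right
ends of $\ell$-windows that are at least $p$. Let $q_\ell(i)$ be the $i$th
largest among their left ends that are at most $p$.

Among the $\ell$-windows with right end at least $p$, those containing $p$ come
first. The symmetric statement holds on the left. By (d), every $\ell$-window
containing $p$ therefore equals $[q_\ell(i),r_\ell(i')]$ for some $i,i'\le6$.

By (b), the right ends at level $\ell+1$ are among the right ends at level
$\ell$, and likewise for left ends. So, wherever they are defined,
$r_\ell(i')$ is nondecreasing in $\ell$ and $q_\ell(i)$ is nonincreasing in
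$\ell$. The windows with the same pair $(i,i')$ thus form a chain.
\end{proof}

\section{Frequent windows}

Let $\#_z(w)$ be the number of occurrences of $w$ in $z$, overlapping ones
included. Put
\[
\theta=\lceil\log n\rceil^3,\qquad \theta_\ell=\theta+6\ell .
\]

\begin{definition}
A string $w\in W_\ell$ is \emph{frequent} in $z$ if $\#_z(w)\ge\theta_\ell$.
Let $F(z)$ be the set of strings, of all levels, that are frequent in $z$.
\end{definition}

If $w$ is a substring of $w'$, then $\#_z(w)\ge\#_z(w')$. Since the thresholds
increase with the level, all windows inside a frequent window are frequent.

\subsection{An edit changes few frequent windows}

\begin{lemma}\label{stable}
If $\ed(x,y)\le k$, then the symmetric difference of $F(x)$ and $F(y)$ has at
most $72k$ elements.
\end{lemma}

\begin{proof}
Performing the deletions first, we can pass from $x$ to $y$ through strings of
length at most $n$. So it suffices to show that $|F(z)\setminus F(z')|\le36$
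whenever $z$ and $z'$ differ by one edit.

By item (3) there is a position $p$ of $z$ such that every interval avoiding
$p$ is intact. Intact occurrences of a string in $z$ give distinct occurrences
in $z'$. Let $w\in F(z)\setminus F(z')$ have level $\ell$. Then some occurrence
of $w$ contains $p$. By (d) at most six occurrences do, so
\begin{equation}\label{border}
\theta_\ell\le\#_z(w)<\theta_\ell+6 .
\end{equation}
Choose one occurrence containing $p$ for each such $w$. Suppose that two of the
chosen occurrences lie in the same chain of Lemma~\ref{chains}. Then they spell
strings $w$ and $w'$ of levels $\ell<\ell'$, with $w$ a substring of $w'$.
By \eqref{border},
\[
\theta_{\ell'}\le\#_z(w')\le\#_z(w)<\theta_\ell+6\le\theta_{\ell'},
\]
which is impossible. Hence each of the $36$ chains holds at most one chosen
occurrence.
\end{proof}

\begin{remark}
The slope of the thresholds is what makes this argument work. With one
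threshold for all levels, all the windows in a chain could have their count
exactly at the threshold, and a single edit would make all of them rare.
\end{remark}

\subsection{Sending the dictionary}

From now on write $F=F(y)$. This set has at most $nL$ elements.

\begin{definition}
The \emph{dictionary} $D$ consists of all single symbols, and of all nonempty
strings of length at most $n$ that occur in $uuu\cdots$ for some nonempty
prefix $u$ of a member of $F$. For a string $v$, let $\|v\|$ be the least
number of dictionary words whose concatenation is $v$.
\end{definition}

The dictionary has $n^{O(1)}$ elements and is closed under taking nonempty
substrings. Given $F$, one can compute $D$ and $\|v\|$ in polynomial time.

Bob uses item (6) to choose a name function $H$ that is injective on the union
of $D$ and the set of substrings of $y$. His message begins with the prime that
defines $H$.

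\begin{lemma}\label{dictionary}
Alice can learn $F$, and hence $D$, from $O(k\log n)$ bits.
\end{lemma}

\begin{proof}
For $z=x$ and $z=y$ consider the set of pairs $(\ell,H(w))$ with
$w\in F(z)\cap W_\ell$. By Lemma~\ref{stable} these two sets differ in at most
$72k$ pairs. By item (5), Alice learns Bob's set from $O(k\log n)$ bits.

It remains to recover the strings from their names. At level $0$ the names
reveal the strings. Let $\ell\ge1$, and suppose that Alice knows
$F\cap W_{\ell-1}$.

The \emph{record} of $w\in W_\ell$ lists the runs of $(\ell-1)$-windows in $w$.
For each run it gives the name of the string spelled and the number of windows.
By (b) a record fits in $O(\log^2n)$ bits. If $w\in F$, then all its
$(\ell-1)$-windows belong to $F$, so Alice recognizes them by name. By (a) she
knows their offsets, and so she can rebuild $w$ from its record.

Both parties arrange the names of $F\cap W_\ell$ in increasing order. For each
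name, Alice guesses a member of $W_\ell$ that has this name and occurs most
often in $x$. If none occurs, she uses a blank record.

Suppose that her guess for $w$ is wrong. One possibility is that at least
$\theta/2$ occurrences of $w$ in $y$ are not intact. Otherwise $w$ occurs more
than $\theta/2$ times in $x$, and then so does her guess $w'\ne w$. Since
$H(w')=H(w)$, the string $w'$ is not a substring of $y$, so none of its
occurrences in $x$ is intact. In both cases the error accounts for at least
$\theta/2$ non-intact $\ell$-windows, and different names account for different
windows.

By (d) and item (3), each of the two strings has at most $6k$ non-intact
$\ell$-windows. So at most $\lfloor24k/\theta\rfloor$ records are wrong, and
item (4) corrects them. Over all levels this costs
\[
L\cdot\lfloor24k/\theta\rfloor\cdot O(\log^2n)=O(k)
\]
bits.
\end{proof}

\section{Rare windows}

Both parties now know $F$, and both use this same set in the next definition.

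\begin{definition}
An \emph{anchor} of a string $z$ is a window that does not spell a member of
$F$, while every window properly inside it does. Cutting $z$ just before the
first position of every anchor divides it into \emph{segments}.
\end{definition}

Being an anchor depends only on what the interval spells. No anchor contains
another, so the anchors form a sequence $A_1,\dots,A_m$ in which both ends
strictly increase. By Lemma~\ref{chains}, every position lies in at most $36$
anchors.

Write $z=S_0S_1\cdots S_m$, where for $i\ge1$ the segment $S_i$ starts with the
first symbol of $A_i$. Only $S_0$ may be empty. The string spelled by an anchor
is not in $F$, so it occurs fewer than $\theta_L$ times in $y$.

\subsection{Segments are short in the dictionary}

\begin{lemma}\label{short}
Every segment $S$ of $y$ satisfies $\|S\|=O(\log^2n)$.
\end{lemma}

\begin{proof}
Assume that $S$ is nonempty, and remove its first symbol. The remaining string
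$v$ contains no anchor, because no anchor starts in it. A window that does not
spell a member of $F$ always contains an anchor. Hence all windows of $v$ spell
members of $F$.

Consider a run of windows of $v$, spelling $w\in F$. If the run has one window,
its union spells $w$. Otherwise, by (a), its windows overlap or abut and are
spaced $\pi(w)$ apart. Their union then spells a prefix of $uuu\cdots$, where
$u$ consists of the first $\pi(w)$ symbols of $w$. In both cases the union
spells a dictionary word.

For each position of $v$, consider the highest level $\ell$ at which some
window of $v$ contains it. That window lies in no $(\ell+1)$-window, so it
belongs to one of the $O(\log n)$ exceptional runs of (c). There are at most
$L$ levels. Therefore $v$ is covered by $O(\log^2n)$ intervals that spell
dictionary words. Since $D$ is closed under substrings, we can trim these
intervals to obtain a factorization of $v$.
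\end{proof}

\subsection{Sending the order of the segments}

\begin{lemma}\label{order}
Alice can learn the names of the segments of $y$, in order, from
$O(k\log n\log\log n)$ bits.
\end{lemma}

\begin{proof}
Place a start marker before each of $x$ and $y$, and an end marker after each.
Match the corresponding markers in the alignment of item (3). Treat the markers
as additional anchors $A_0$ and $A_{m+1}$, with two reserved names.

For $i=0,\dots,m$, the $i$th \emph{link} of a string is the interval from the
start of $A_i$ to the end of $A_{i+1}$. Associate with it the triple
\[
\bigl(H(A_i),\ H(S_i),\ H(A_{i+1})\bigr),
\]
where the name of an anchor means the name of the string it spells. Call the
first component the \emph{key}.

An anchor that comes between $A_i$ and $A_{i+1}$ in the order would lie inside
the link. Consequently, being a link depends only on what an interval spells,
and so does the triple. The intact links of $x$ thus correspond, in order, to
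the intact links of $y$, with equal triples.

A position lies in at most $36$ anchors and hence in at most $37$ links. So
each string has at most $37k$ non-intact links. The two sequences of triples
therefore have a common subsequence that omits at most $37k$ terms of each.

Sort each sequence by key, keeping triples with equal keys in their original
order. Call the results $Z_x$ and $Z_y$. They are strings of length at most
$n+1$ over an alphabet of size $n^{O(1)}$. The common subsequence, sorted in the
same way, is a subsequence of both. Hence
\[
\ed(Z_x,Z_y)\le74k .
\]

Bob chooses a second name function $H'$ that is injective on the substrings of
$Z_y$, and sends it. Call the triples with a given key a \emph{group}. In each
of $Z_x$ and $Z_y$ a group is a substring. Each party forms the set of pairs
consisting of a key and the $H'$-name of its group.

The groups of $Z_x$ and $Z_y$ can differ only for the keys of omitted triples.
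So the two sets differ in at most $148k$ pairs, and Alice learns Bob's set from
$O(k\log n)$ bits by item (5). After sorting it by key, she knows in order the
names of the groups that make up $Z_y$.

Because $H$ is injective on the substrings of $y$, every group of $Z_y$ has at
most $\theta_L=O(\log^3n)$ triples. Apply Lemma~\ref{halve} to $Z_x$ and $Z_y$ a
total of $\lceil\log\theta_L\rceil$ times, with the rule that cuts a string in
the middle and leaves single symbols alone. This costs
$O(k\log n\log\log n)$ bits. Alice then has the names of the single triples of
$Z_y$, and hence $Z_y$ itself.

It remains to undo the sorting. Alice starts with the name of the start marker
as the current key. She repeatedly takes the first unused triple with the
current key, and makes its third component the new key. The order within each
group is the original order. By induction, she therefore takes the triples in
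the order of the links of $y$. She stops at the end marker. The second
components are the required names.
\end{proof}

\subsection{The complete protocol}

\begin{proof}[Proof of Theorem~\ref{main}]
Bob sends the prime defining $H$, followed by the messages of
Lemmas~\ref{dictionary} and~\ref{order}. Alice then knows $D$ and the names of
the nonempty segments of $y$, in order.

Use the following cutting rule. A dictionary word is left alone. For any other
string $v$, take a shortest factorization into dictionary words, with ties
broken in a fixed way, and cut it after $\lceil\|v\|/2\rceil$ factors. Both
parties can compute this rule, and each piece $v'$ satisfies
$\|v'\|\le\lceil\|v\|/2\rceil$.

By Lemma~\ref{short}, after $O(\log\log n)$ applications of Lemma~\ref{halve}
to $x$ and $y$, every piece of $y$ is a dictionary word. These applications
cost $O(k\log n\log\log n)$ bits. Since $H$ is injective on $D$, Alice looks up
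each piece by its name and outputs the concatenation, which is $y$.

Everything Bob sends depends only on $y$, $n$ and $k$. The numbers of halving
steps and the bounds on the numbers of errors are fixed in advance. Alice can
split the message into its parts, because the format of each part is determined
by what she has already decoded. All steps take time polynomial in $n$.
\end{proof}

\begin{remark}
The factor $\log\log n$ comes only from the two uses of repeated halving, one
inside the groups and one inside the segments. The rest of the message has
$O(k\log n)$ bits. Whether deterministic polynomial-time protocols can reach
$O(k\log(n/k))$ is left open.
\end{remark}

\section{Individual pairs and systematic codes}

Following \cite{BKVV}, let $\CC^{\alpha}_{I,\text{1-way}}(x,y)$ be the least
number of bits sent on $(x,y)$ by a one-way protocol $P$ that always halts, is
correct on $(x,y)$, and has $C(P|n)\le\alpha$.

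\begin{corollary}\label{individual}
For all different binary strings $x,y$ of length $n\ge4$,
\[
\CC^{\log\log n+O(1)}_{I,\text{1-way}}(x,y)
=O\bigl(\ed(x,y)\log n\log\log n\bigr),
\]
and the bound is attained by a protocol that runs in polynomial time on all
inputs.
\end{corollary}

\begin{proof}
Use Theorem~\ref{main} with $k$ equal to the least power of two that is at
least $\ed(x,y)$. Given $n$, this number can be specified with
$\log\log n+O(1)$ bits. On pairs where decoding fails, a clock stops Alice.
\end{proof}

A code is \emph{systematic} if every codeword begins with the message. Cheng et
al.\ \cite{CJLW} construct codes for $k$ edits with redundancy $O(k\log n)$,
but these first alter the message to make it look random. For efficient
systematic codes and general $k$, the best previous bound known to us is again
$O(k\log^2(n/k))$. We use the standard reduction to document exchange
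\cite{Be15,CJLW,Ha19}.

\begin{corollary}\label{codes}
For all $n\ge4$ and $1\le k\le n$ there is a systematic binary code for $n$-bit
messages that corrects $k$ insertions and deletions, has redundancy
$O(k\log n\log\log n)$, and is encoded and decoded in deterministic polynomial
time.
\end{corollary}

\begin{proof}
Schulman and Zuckerman \cite{SZ} give binary codes $E$ of constant rate, with
polynomial-time encoding and decoding, that correct a constant fraction of
insertions and deletions. Let $M(y)$ be Bob's message for $2k$ edits. Pad it to
a fixed length $O(k\log n\log\log n)$ that is large enough for $E$ to correct
$2k$ edits. Encode $y$ as $y\,E(M(y))$.

After at most $k$ edits, the first $n$ received bits are within $2k$ edits of
$y$, and the remaining bits are within $2k$ edits of $E(M(y))$. The decoder
recovers $M(y)$ from the second part and runs Alice's algorithm on the first.
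\end{proof}

\section{Summary of bounds for comparison}

The list gives the length of one message for binary strings within $k$ edits,
where $2\le k\le n^{1-\gamma}$ and $\gamma>0$ is fixed.
\begin{itemize}
\item Every correct deterministic protocol: $\Omega(k\log n)$, by item (1).
\item Deterministic, no time bound: $O(k\log n)$, by \cite{Or93}.
\item Randomized, polynomial time: $O(k\log n)$, by \cite{Ha19}.
\item Deterministic, polynomial time, random $y$: $O(k\log n)$, by \cite{CJLW}.
\item Deterministic, polynomial time, every $y$: $O(k\log^2n)$, by
\cite{CJLW,Ha19}.
\item Deterministic, polynomial time, every $y$: $O(k\log n\log\log n)$, by
Theorem~\ref{main}.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ACT}
S. Agarwal, V. Chauhan, A. Trachtenberg,
Bandwidth efficient string reconciliation using puzzles,
\emph{IEEE Trans. Parallel Distrib. Syst.} 17 (2006).

\bibitem{BZ}
B. Bauwens, M. Zimand,
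Universal almost optimal compression and Slepian--Wolf coding in probabilistic
polynomial time, arXiv:1911.04268.

\bibitem{Be15}
D. Belazzougui,
Efficient deterministic single round document exchange for edit distance,
arXiv preprint, 2015.

\bibitem{BKVV}
H. Buhrman, H. Klauck, N. Vereshchagin, P. Vit\'anyi,
Individual communication complexity, arXiv:cs/0304012.

\bibitem{CJLW}
K. Cheng, Z. Jin, X. Li, K. Wu,
Deterministic document exchange protocols, and almost optimal binary codes for
edit errors, \emph{Proc. FOCS}, 2018.

\bibitem{CV}
R. Cole, U. Vishkin,
Deterministic coin tossing with applications to optimal parallel list ranking,
\emph{Information and Control} 70 (1986).

\bibitem{CPSV}
G. Cormode, M. Paterson, S. C. Sahinalp, U. Vishkin,
Communication complexity of document exchange, \emph{Proc. SODA}, 2000.

\bibitem{Ha19}
B. Haeupler,
Optimal document exchange and new codes for insertions and deletions,
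\emph{Proc. FOCS}, 2019 (preprint 2018).

\bibitem{IMS}
U. Irmak, S. Mihaylov, T. Suel,
Improved single-round protocols for remote file synchronization,
\emph{Proc. INFOCOM}, 2005.

\bibitem{MSU}
K. Mehlhorn, R. Sundar, C. Uhrig,
Maintaining dynamic sequences under equality tests in polylogarithmic time,
\emph{Algorithmica} 17 (1997).

\bibitem{Or93}
A. Orlitsky,
Interactive communication of balanced distributions and of correlated files,
\emph{SIAM J. Discrete Math.} 6 (1993).

\bibitem{SV}
S. C. Sahinalp, U. Vishkin,
Symmetry breaking for suffix tree construction, \emph{Proc. STOC}, 1994.

\bibitem{SZ}
L. J. Schulman, D. Zuckerman,
Asymptotically good codes correcting insertions, deletions, and transpositions,
\emph{IEEE Trans. Inform. Theory} 45 (1999).

\bibitem{SGB}
J. Sima, R. Gabrys, J. Bruck,
Optimal systematic $t$-deletion correcting codes, \emph{Proc. ISIT}, 2020.

\bibitem{ZXX}
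J. Zhang, X. Xiao, X. Xie,
PrivTree: a differentially private algorithm for hierarchical decompositions,
\emph{Proc. SIGMOD}, 2016.

\end{thebibliography}

\end{document}
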